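\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\p}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\arccot}{arccot}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Velocity selection for Taylor bubbles]
{Zero surface tension limit and velocity selection for plane Taylor bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
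We consider a long bubble rising steadily in a vertical channel of ideal fluid. This free surface flow violates Taylor's sign condition, and it has been conjectured since 1984 that its speed is selected by the zero surface tension limit. We prove that a bubble free of capillary ripples exists for every sufficiently small surface tension. As the surface tension vanishes, these bubbles converge to a single limit, whose Froude number lies between $0.21$ and $0.23$. They cannot be deformed through ripple-free bubbles so as to reach any other limiting speed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem}

This paper deals with an infinitely long gas bubble which rises at constant speed $U_0$ in a plane vertical channel of width $2a$. The surrounding fluid is ideal, incompressible and irrotational. It has density $\varrho$ and is subject to gravity $g_0$ and surface tension $T$. We work in the frame of the bubble and take $a$ and $U_0$ as units. The remaining parameters are
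\[
g=\frac{g_0a}{U_0^2}=\frac1{2F^2},\qquad \ka=\frac{T}{\varrho aU_0^2},
\]
where $F=U_0/\sqrt{2ag_0}$ is the Froude number. The fluid occupies $\Omega=\{|x|<1,\ y>\zeta(x)\}$, where $\zeta\in C^\infty(-1,1)$ is even, $\zeta(0)=0$, and $\zeta(x)\to-\infty$ as $|x|\to1$. It therefore escapes in two thin jets along the walls. The velocity potential satisfies
\begin{equation}\label{pot}
\Delta\phi=0\ \text{ in }\Omega,\qquad \p_n\phi=0\ \text{ on }\p\Omega,\qquad
\nabla\phi\to(0,-1)\ \text{ as }y\to+\infty,
\end{equation}
and has a bounded stream function. These conditions determine the flow from $\zeta$. We call $(g,\zeta)$, with $g>0$, a \emph{bubble} if Bernoulli's law
\begin{equation}\label{bern}
\frac12|\nabla\phi|^2+g\zeta+\ka\Bigl(\frac{\zeta'}{\sqrt{1+\zeta'^2}}\Bigr)'=B
\qquad\text{on }y=\zeta(x)
\end{equation}
holds for some constant $B$. Here $\ka$ is given and $g$ is unknown.

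Equations \eqref{pot}--\eqref{bern} are the steady water wave equations with the fluid above the gas. For the Cauchy problem, the zero surface tension limit was justified by Ambrose and Masmoudi \cite{AM} in infinite depth and by Ming and Zhang \cite{MZ} over a flat bottom. These results rest on Taylor's sign condition $-\p_nP>0$ for the pressure. At the apex of a bubble $-\p_nP=-g<0$, and the limit is expected to behave quite differently. It should discard most solutions of the problem with $\ka=0$, and so fix the speed.

The question of the speed goes back to Dumitrescu \cite{Du} and Davies and Taylor \cite{DT}. In the plane case with $\ka=0$, Birkhoff and Carter \cite{BC} computed $F\approx0.23$. Garabedian \cite{Ga} argued that there is a continuum of solutions, and proposed that the fastest one is observed. Vanden-Broeck \cite{VB1} found round-nosed bubbles numerically for all $F$ below $F_c\approx0.36$. He then discovered \cite{VB2} that for $\ka>0$ only discrete speeds occur, and that $F$ tends to a value near $0.23$ as $\ka\to0$. Further computations and formal solvability theories can be found in \cite{CS,KL,DV}. To our knowledge, neither this selection nor the existence of a single bubble with $\ka>0$ has been proved.

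The closest rigorous work we know is that of Xie and Tanveer \cite{XT} on Saffman--Taylor fingers. There the solutions without surface tension are explicit, and selection is reduced to the vanishing of a Stokes constant for an inner differential equation. For the present problem no explicit solution is available.

\subsection{Presentation of the result}

Let $Z=y+ix$, let $w(Z)=\phi+i\psi$ be the complex potential with $w(0)=0$, and put $V=-dw/dZ$. The function $w$ maps $\Omega_+=\Omega\cap\{x>0\}$ conformally onto the strip
\[
\Sigma=\{-1<\Im w<0\}.
\]
The half-lines $(0,\infty)$ and $(-\infty,0)$ correspond to the free surface and to the axis of the channel. The line $\Im w=-1$ corresponds to the wall. The variable $u=(1-e^{\pi w})^{1/2}$ maps $\Sigma$ onto the first quadrant, and sends the wall point $\phi-i$ to
\begin{equation}\label{sphi}
s=(1+e^{\pi\phi})^{1/2}\in(1,\infty).
\end{equation}
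By reflection in the axis and the wall, $A=u/V$ is holomorphic and has no zeros in $\Re u>0$, and $A(1)=1$. We define a decreasing function $b:\R\to(0,\pi)$ by
\[
\cot b(\phi)=\phi-\tfrac14(1+|\phi|).
\]

\begin{definition}
A bubble is \emph{waveless} if for some $C$
\begin{equation}\label{waveless}
|V^2V_w-g|\le C\phi^{-5/3}\qquad\text{for }w\in\Sigma,\ \phi\ge1.
\end{equation}
It is \emph{principal} if, for a measurable function $\beta$ on the wall with $0\le\beta\le b$,
\begin{equation}\label{A}
A(u)=\exp\Bigl(\frac1\pi\int_1^\infty\bigl(\pi-\beta(s)\bigr)\Bigl(\frac1{s+1}-\frac1{s+u}\Bigr)ds\Bigr).
\end{equation}
\end{definition}

In a thin jet $V^2V_w$ is the acceleration to leading order, so \eqref{waveless} says that the jets fall freely and carry no train of capillary ripples. Formula \eqref{A} says that $A$ extends to $\C\setminus(-\infty,-1]$ and preserves the upper half-plane, with a lower bound for its argument on the cut.

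Our results are the following.

\begin{theorem}\label{thm1}
There exists $\ka_0>0$ such that for every $\ka\in(0,\ka_0]$ there is a principal bubble. Every principal bubble with $0\le\ka\le\ka_0$ is waveless, and its profile $\zeta$ is real analytic on $(-1,1)$ and strictly decreasing on $(0,1)$.
\end{theorem}

\begin{theorem}\label{thm2}
For $\ka=0$ there is exactly one principal bubble $(g_*,\zeta_*)$, and its Froude number satisfies $0.21<F_*<0.23$. For any choice of principal bubbles $(g_\ka,\zeta_\ka)$,
\[
F_\ka\to F_*\quad\text{and}\quad\zeta_\ka\to\zeta_*\ \text{ in }C^\infty_{loc}(-1,1)\qquad\text{as }\ka\to0.
\]
\end{theorem}

The last result shows that, once $\ka>0$, the equations themselves preserve the property of being principal. In particular, no continuous deformation can move the speed away from $F_*+o(1)$.

\begin{theorem}\label{thm3}
Let $(\ka_\tau,g_\tau,\zeta_\tau)$, $0\le\tau\le1$, be a path of bubbles which is continuous in $(0,\ka_0]\times(0,\infty)\times C^\infty_{loc}(-1,1)$ and satisfies \eqref{waveless} uniformly in $\tau$. If one of these bubbles is principal, then all of them are.
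\end{theorem}

Let us explain the method. A perturbation argument on the free surface meets two difficulties. The linearized operator degenerates at the stagnation point, and the solvability condition which fixes $F$ is expected to be exponentially small in $\ka$. We avoid both by continuing Bernoulli's law analytically across the fluid and solving it \emph{on the wall}. There it becomes a Riccati equation which is damped in the upstream direction. The argument of its non-oscillating solution defines a map $\beta\mapsto\cT\beta$. A universal inequality for functions of the form \eqref{A} shows that $\cT$ preserves the set $\{0\le\beta\le b\}$, so it has a fixed point. A fixed point satisfies only one of the two real equations contained in the continued Bernoulli law. We recover the other by a nodal line argument, in which the sign of $\ka$ is essential.

\begin{remark}
These theorems establish selection for one family of bubbles, with the limiting speed observed in \cite{VB2}. The computations also show slower families, which we do not study. We do not claim that the principal bubble is unique for fixed $\ka>0$.
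\end{remark}

\begin{remark}
Several ingredients are classical. The continuation of a free boundary by a complex differential equation is due to Lewy \cite{Le}. The Riccati structure of the capillary Bernoulli law was used by Tanveer \cite{Ta} and Crowdy \cite{Cr}. Continuation to a slit plane was used for Stokes waves by Plotnikov and Toland \cite{PT}. Our uniqueness proof combines Lavrentiev's comparison argument (see \cite{Gi}), a transform of Baiocchi type, and the sliding method \cite{BN}.
\end{remark}

\noindent{\bf Organization of the paper.} Section 2 rewrites the problem in terms of $\beta$. Section 3 contains estimates which are uniform in $\beta$. In Section 4 we solve the Riccati equation and construct $\cT$. Theorems \ref{thm1} and \ref{thm2} are proved in Section 5, and Theorem \ref{thm3} in Section 6.

\subsection{Notation}

The following conventions are used throughout.

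- A function of $u$ in the first quadrant is also regarded as a function of $w\in\Sigma$. A function on the wall is regarded as a function of $\phi$ or of $s$, through \eqref{sphi}.

- For $w\in\Sigma$ we write $\phi=\Re w$, and $d=1+\Im w$ is the distance to the wall.

- $U(\phi)=V(\phi-i)$ is the speed on the wall.

- $\phi_\pm=\max(\pm\phi,0)$ and $\om(\phi)=(1+\phi_+)^{-1}$. The function $\arccot$ takes values in $(0,\pi)$.

- $\cK=\{\beta\in L^\infty(\R):0\le\beta\le b\}$. With the weak-$*$ topology this is a compact, convex, metrizable set.

- In Sections 2--5, the positive constants $c,C$ and all limits are uniform in $\beta\in\cK$ and in small $\ka$. We write $f_1\asymp f_2$ if $cf_2\le f_1\le Cf_2$.

\section{The free boundary problem on a strip}

Let $\beta\in\cK$, define $A$ by \eqref{A}, and put $V=u/A$. The function $A$ is holomorphic and has no zeros in $\C\setminus(-\infty,-1]$. It satisfies $0<\arg A(u)\le\arg(1+u)$ for $\Im u>0$, and it depends continuously on $\beta$, locally uniformly in $u$. We have
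\begin{equation}\label{P}
\frac{2A(u)}{1+u}=\exp\Bigl(\frac1\pi\int_1^\infty\beta(s)\Bigl(\frac1{s+u}-\frac1{s+1}\Bigr)ds\Bigr).
\end{equation}
This function is positive on $(-1,\infty)$ and has nonpositive imaginary part for $\Im u>0$. Such a function is a nonnegative constant plus the Stieltjes transform of a positive measure on the cut \cite[Chapter 7]{SSV}. Hence it equals $\int_{[0,1]}\frac{1+r}{1+ru}\,d\nu(r)$ for a probability measure $\nu$. The solution of $Z_w=-1/V$ which vanishes at $u=0$ is
\begin{equation}\label{Z}
Z(u)=\frac2\pi\int_0^u\frac{A(v)}{1-v^2}\,dv=\frac1\pi\int_{[0,1]}\log\frac{1+ru}{1-u}\,d\nu(r).
\end{equation}

In the plane slit along $(-\infty,-1]$ and $[1,\infty)$ we define
\[
D(u)=Z(u)+Z(-u),\qquad R(u)=-i\Bigl(\frac{A(u)}{A(-u)}\Bigr)^{1/2},\qquad q=VR,
\]
with $R(0)=-i$, and
\[
k=-iVR_w=\frac{\pi(1-u^2)}{4\sqrt{A(u)A(-u)}}\Bigl(\frac{A'(u)}{A(u)}+\frac{A'(-u)}{A(-u)}\Bigr).
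\]
On the free surface $u=it$, $t>0$, we have $-u=\bar u$. Thus $D=2y$ and $q=|V|$ there, and $k=-|V|\p_\phi\arg V$ is the curvature, counted positive where the bubble is convex. The argument of $R$ is bounded, and
\begin{equation}\label{Dw}
-D_w=\frac{1+R^{-2}}V\ \text{ in }\Sigma,\qquad \arg R=-\frac\beta2\ \text{ a.e. on the wall}.
\end{equation}

We attach to $\beta$ and $\ka$ the real numbers
\begin{equation}\label{gB}
B=-\ka k(0),\qquad g=\frac{\pi\bigl(A(0)^{-2}+\ka k_{uu}(0)\bigr)}{2A'(0)}.
\end{equation}
Since $A'(0)>0$ and $\cK$ is compact, $B=O(\ka)$ and $g\asymp1$ for small $\ka$. Finally we set $h=2B-gD$ and
\begin{equation}\label{E}
E=q^2-h-2\ka k=q^2-h+2i\ka\Bigl(q_w-\frac{V_w}Vq\Bigr).
\end{equation}
The function $E$ is even in $u$, and is real on the axis and on the free surface. Bernoulli's law reads $E\equiv0$. The choice \eqref{gB} is the only one for which
\begin{equation}\label{E4}
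E(u)=O(u^4)\qquad\text{as }u\to0.
\end{equation}

\section{Uniform estimates up to the wall}

The elements of $\cK$ have no regularity. The bound $\beta\le b$ is nevertheless enough to control $D$ on the wall.

\begin{proposition}\label{est}
Let $\beta\in\cK$.

\noindent{\bf i.} The function $V_w/V$ and each of its derivatives are $O(\om)$ on the wall and in $\overline\Sigma\cap\{\phi\ge2\}$. The function $U\ge1$ is increasing, and $U'/U\le3/(4\phi)$ for large $\phi$.

\noindent{\bf ii.} The functions $D$ extend continuously to $\overline\Sigma$, where they form a locally bounded and equicontinuous family. As $\phi\to-\infty$, $D=-w+O(|w|^{1/2})$.

\noindent{\bf iii.} For large $\phi$ one has $|R^{\pm2}-1|\le C/(\phi\sqrt d)$ and $|D|\asymp\phi/U$ in $\Sigma$. On the wall, $\Im D\asymp1/U$ and
\begin{equation}\label{holder}
\Bigl|D(\phi+t)-D(\phi)+\frac{2t}{U(\phi)}\Bigr|\le\frac{C|t|^{1/2}}{\phi\,U(\phi)}\qquad\text{for }|t|\le1.
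\end{equation}

\noindent{\bf iv.} On the wall, $\Im D$ is nonincreasing, $0<\Im D\le1$, and
\begin{equation}\label{key}
-\Re D\ge\phi\,\Im D.
\end{equation}
\end{proposition}

\begin{proof}
{\bf i.} By \eqref{P},
\[
\frac{V_w}V=\frac\pi2(1-u^{-2})\Bigl(\frac1{1+u}+\frac1\pi\int_1^\infty\frac{\beta(s)\,u}{(s+u)^2}\,ds\Bigr).
\]
In the variable $\log s$, the kernel decays exponentially away from $\log|u|$, as long as $\arg u$ stays away from $\pm\pi$. For real $u$ it is positive and has mass at most $1$. Since $b\sim4/(3\phi)$ at $+\infty$, we get $0\le\phi U'/U\le2/3+o(1)$. We also get $V_w/V=O(\om)$ for $|\Im w+1|\le1/2$, and for $|\Im w+1|\le3/2$ when $\phi\ge1$. Cauchy's estimates give the bounds on the derivatives.

{\bf ii.} The term $Z(u)$ is holomorphic across the wall, and equals $-w+O(1)$ as $\phi\to-\infty$. It remains to treat $Z(-u)$. For $s>1$ and $t>0$,
\[
\p_t\log|A(-s-it)|=\frac1\pi\int_1^\infty\bigl(\pi-\beta(s')\bigr)\frac{2t(s'-s)}{((s'-s)^2+t^2)^2}\,ds'\ge-\frac{b(s)}{\pi t}.
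\]
Here we used $\beta(s')\le b(s)$ for $s'>s$, and $\beta(s')\ge0$ for $s'<s$. Therefore
\begin{equation}\label{vert}
|A(-s-it)|\le(t_0/t)^{b(s)/\pi}|A(-s-it_0)|\qquad\text{for }0<t<t_0.
\end{equation}
Since $b<\pi$, it follows from \eqref{Z} that $Z(-u)$ is locally H\"older continuous up to the wall, uniformly in $\beta$.

Next, $\pi-b\ge1/(2|\phi|)$ near $-\infty$. If $u$ is close to $1$ and $\pi/4\le\arg(u-1)\le\pi$, then
\[
\log|A(-u)|=-\frac1\pi\int_{1+|u-1|}^2\frac{\pi-\beta(s)}{s-1}\,ds+O(1)\le-\frac12\log|\phi|+C.
\]
Integrating along the real axis and then along a circle about $1$ gives $Z(-u)=O(|\phi|^{1/2})$ in this sector. The remaining points are reached vertically from $s+i(s-1)$. By \eqref{vert}, this adds at most $C|\phi|^{-1/2}/(\pi-b)=O(|\phi|^{1/2})$.

{\bf iii.} By \eqref{P},
\[
R^2=\frac{u+1}{u-1}\,e^{-\Theta},\qquad\Theta=\frac1\pi\int_1^\infty\frac{\beta(s)}{\sinh(\log s-\log u)}\frac{ds}s.
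\]
For large $\phi$ we have $\arg u\asymp d$, so that $|\Theta|\le C\phi^{-1}\log(2/d)$. This proves the bound on $R^{\pm2}$. Together with \eqref{Dw} and {\bf i}, it yields
\[
\Bigl|D_w+\frac2{U(\phi_0)}\Bigr|\le\frac C{\phi_0U(\phi_0)\sqrt d}\qquad\text{for }|\phi-\phi_0|\le1.
\]
Integration along three sides of a square of side $|t|$ gives \eqref{holder}. Vertical integration from the free surface, where $D$ is real, gives $\Im D=(2+O(1/\phi))/U$ on the wall. Finally, $-D\asymp\int_0^\phi U^{-1}\asymp\phi/U$ on the free surface, by {\bf i}.

{\bf iv.} By \eqref{Z},
\begin{equation}\label{Dnu}
D=\frac1\pi\int_{[0,1]}\log\frac{1-r^2u^2}{1-u^2}\,d\nu(r).
\end{equation}
Let $u^2=s^2+it$ with $t\downarrow0$. Since $D$ remains finite, $\nu$ has no atom at $1/s$, and we obtain
\[
\Im D=\nu\bigl([0,1/s)\bigr),\qquad-\Re D=\int\frac1\pi\log\frac{s^2-1}{|1-r^2s^2|}\,d\nu(r).
\]
The last integrand is at least $\phi$ for $r<1/s$, and is nonnegative for $r>1/s$. This proves \eqref{key}. The positivity of $\Im D$ follows from its monotonicity and {\bf iii}.
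\end{proof}

On the wall we have $\Im h<0$, and we write $\beta_h=-\arg h\in(0,\pi)$.

\begin{lemma}\label{hlem}
For small $\ka$ we have, on the wall,
\begin{gather}
|h|\ge c(1+|\phi|)^{1/4},\qquad c\,\om\le\beta_h\le\arccot\phi+C\ka\om,\label{h1}\\
h/(g\phi)\to1,\qquad|\phi|(\pi-\beta_h)\to1\qquad\text{as }\phi\to-\infty.\label{h2}
\end{gather}
Moreover, for every $\delta>0$ there is a smooth function $\tilde h$ such that
\begin{equation}\label{h3}
|\tilde h-h|\le\delta\om^2|h|,\qquad|\tilde h^{(j)}|\le C_{\delta,j}\,\om|h|\quad\text{for }j\ge1.
\end{equation}
\end{lemma}

\begin{proof}
If $B=0$, then \eqref{h1} follows from Proposition \ref{est}, because $U\le C\phi^{3/4}$ and $\Im D/|D|\asymp1/\phi$ for large $\phi$. Adding the real number $2B=O(\ka)$ changes $|h|$ by a factor $1+O(\ka)$, and changes $\beta_h$ by $O(\ka\om)$. As $\phi\to-\infty$, parts {\bf ii} and {\bf iv} give $\Re D\sim|\phi|$ and $\Im D\to1$. This proves \eqref{h2}.

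Let $\tilde h$ be the convolution of $h$ with an even mollifier of radius $t\le1$. For large positive $\phi$ we have $1/U\asymp\om|h|$, so \eqref{holder} gives \eqref{h3} if $t$ is small. For $\phi\le-M(\delta)$, \eqref{h3} follows from $h\sim g\phi$. On the remaining compact interval it follows from equicontinuity, after decreasing $t$.
\end{proof}

\section{The Riccati equation}

We now freeze $h$ and $U$ in the equation $E=0$, and solve on the wall
\begin{equation}\label{ric}
2i\ka\,\cL Q=h-Q^2,\qquad\cL Q=Q'-\frac{U'}UQ.
\end{equation}
The root $\sqrt h$ is taken in the fourth quadrant.

\begin{proposition}\label{slow}
For every sufficiently small $\eps>0$ there is $\ka_0>0$ such that, for $0<\ka\le\ka_0$ and $\beta\in\cK$, equation \eqref{ric} has a solution on $\R$ with
\begin{equation}\label{close}
\bigl|Q/\sqrt h-1\bigr|\le\eps\om.
\end{equation}
On any half-line $[\phi_0,\infty)$, it is the only solution satisfying \eqref{close}.
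\end{proposition}

\begin{proof}
Let $\delta$ be small compared with $\eps$, and let $\tilde h$ be given by Lemma \ref{hlem}. For small $\ka$ we define
\[
Q_0=\tilde h^{1/2},\qquad Q_{n+1}=(\tilde h-2i\ka\,\cL Q_n)^{1/2}\quad(0\le n\le7),
\]
choosing the roots close to $\sqrt h$. We have $Q_{n+2}^2-Q_{n+1}^2=-2i\ka\cL(Q_{n+1}-Q_n)$. By \eqref{h3}, Proposition \ref{est}{\bf i} and induction on $n$, it follows that
\[
|\p_\phi^j(Q_{n+1}-Q_n)|\le C_{\delta,j}\,\om|Q_0|\,(\ka/|Q_0|)^{n+1}\qquad(j\ge0).
\]
By \eqref{h1}, $|Q_0|^{-8}\le C\om$. Put $W=\om|Q_0|$. If $\ka$ is small in terms of $\delta$, the residual
\[
f=h-Q_7^2-2i\ka\cL Q_7=h-\tilde h+Q_8^2-Q_7^2
\]
therefore satisfies $|f|\le3\delta W^2$. With $Q=Q_7+We$, equation \eqref{ric} becomes
\[
e'=\Lambda e+\frac{f/W-We^2}{2i\ka},\qquad\Lambda=\frac{iQ_7}\ka+\frac{U'}U-\frac{W'}W.
\]
The lower bound on $\beta_h$ gives $-\Im Q_7\ge cW$. The last two terms of $\Lambda$ are bounded by $C_\delta W$. Hence $\Re\Lambda\ge cW/\ka$ for small $\ka$, with $c$ independent of $\delta$. Since $\int_0^\infty W=\infty$, the bounded solutions $e$ are the fixed points of
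\[
e\longmapsto-\int_\phi^\infty\exp\Bigl(-\int_\phi^{t}\Lambda\Bigr)\frac{(f/W-We^2)(t)}{2i\ka}\,dt.
\]
On the ball $\|e\|_\infty\le2\eps$, this map is bounded by $C(\delta+\eps^2)$ and has Lipschitz constant $C\eps$, where $C$ is independent of $\delta$. It has a unique fixed point there, on $\R$ as well as on any half-line, and $\|e\|_\infty\le\eps/4$. This gives \eqref{close}. Conversely, \eqref{close} implies $\|e\|_\infty\le2\eps$.
\end{proof}

We define $\cT\beta=-2\arg Q$.

\begin{proposition}\label{self}
If $\eps$ and $\ka_0$ are small enough, then for all $\beta\in\cK$ and all $\phi$,
\begin{equation}\label{strict}
0<\cT\beta<b,\qquad\Re Q>0,\qquad\Re(h/Q)>0.
\end{equation}
The map $\cT:\cK\to\cK$ is continuous.
\end{proposition}

\begin{proof}
Put $\sigma=\pi-\cT\beta$ and $\sigma_h=\pi-\beta_h$. Dividing \eqref{ric} by $Q$ and taking real parts, we find
\[
-\frac{\ka\sigma'}{|Q|}=\frac{|h|}{|Q|^2}\sin\Bigl(\sigma_h-\frac\sigma2\Bigr)-\sin\frac\sigma2.
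\]
By \eqref{h2} and \eqref{close}, if $M$ is large and $\eps$ is small, then
\begin{equation}\label{near}
|\phi|\sigma_h\ \text{ and }\ |h|/|Q|^2\ \text{ belong to }[0.98,\,1.02]\qquad\text{for }\phi\le-M.
\end{equation}
The right-hand side above is then at least $0.06/|\phi|$ where $|\phi|\sigma=0.9$, and at most $-0.06/|\phi|$ where $|\phi|\sigma=1.1$. Since $|Q|\asymp|\phi|^{1/2}$, the inequalities
\begin{equation}\label{barrier}
0.9<|\phi|\sigma<1.1
\end{equation}
propagate towards $-\infty$, provided $M$ is large. We fix such an $M$.

By \eqref{close}, $|\cT\beta-\beta_h|\le3\eps\om$. Hence \eqref{barrier} holds at $\phi=-M$ if $\eps$ is small, and so it holds for all $\phi\le-M$. In this range $\pi-b\le0.8/|\phi|<\sigma$ and $\sigma_h>\sigma/2$, which gives \eqref{strict}. For $\phi\ge-M$ we have $b-\arccot\phi\ge c\,\om$. There \eqref{strict} follows from \eqref{h1} and \eqref{close}, after decreasing $\eps$ and $\ka_0$.

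Let $\beta_n\to\beta$ in $\cK$. The coefficients of \eqref{ric} converge locally uniformly; for $h$ this uses Proposition \ref{est}{\bf ii}. The corresponding solutions are locally bounded in $C^1$, and every limit point satisfies \eqref{ric} and \eqref{close}. By uniqueness, $\cT\beta_n\to\cT\beta$ pointwise, hence in $\cK$.
\end{proof}

\section{The nonlinear problem and its zero surface tension limit}

\subsection{Bubbles with surface tension}

We first check that the equation $E\equiv0$ describes exactly the principal bubbles.

\begin{lemma}\label{geom}
Let $0\le\ka\le\ka_0$. A function $\beta\in\cK$ corresponds to a principal bubble if and only if $E\equiv0$. In that case $\zeta$ is analytic on $(-1,1)$ and strictly decreasing on $(0,1)$, and the bubble is waveless.
\end{lemma}

\begin{proof}
For a principal bubble, \eqref{bern} says that $E$, formed with the constants $g$ and $B$ of the bubble, vanishes on the imaginary axis. Hence $E\equiv0$, and these constants are given by \eqref{gB}.

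Conversely, let $E\equiv0$. On the free surface $k=O(U/\phi)$, so $|V|^2=-gD+O(1)$. By Proposition \ref{est}, $|V|\asymp U\asymp\phi^{1/3}$ at $+\infty$. In particular $\nu(\{0\})=\lim2/U=0$. Now $0<\arg A(it)<\pi/2$ for $t>0$. By \eqref{Z}, as $t$ runs over $(0,\infty)$, $x$ increases from $0$ to $1$ and $y$ decreases from $0$ to $-\infty$, and $dx/dt>0$ also at $t=0$. Thus $Z(i\R)$ is the graph of an even analytic function $\zeta$. Since $\Re Z_w=-\Re(1/V)<0$ in the convex set $\Sigma$, the map $Z$ is injective there. By the boundary correspondence, it maps $\Sigma$ onto $\Omega_+$. We have obtained a bubble.

It remains to prove \eqref{waveless}. Write $f=O_*(\phi^{-\gamma})$ if $f$ and each of its derivatives are $O(\phi^{-\gamma})$ at $+\infty$. Let $\vartheta=\arg V$ on the free surface. Since $V>0$ on the wall, Proposition \ref{est}{\bf i} gives $\vartheta=O_*(\phi^{-1})$. The function $P=V^2/2+g(Z-i)$ is real on the wall, and $P_w=(V^2V_w-g)/V$ is bounded for $\phi\ge1$. On the free surface,
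\[
\Re P=B-\ka|V|\vartheta'-|V|^2\sin^2\vartheta.
\]
Suppose that for some $\gamma\in[0,4/3]$
\begin{equation}\label{boot}
\vartheta'=O_*(\phi^{-1-\min(\gamma,1)}),\qquad\vartheta''=O_*(\phi^{-1-\gamma}).
\end{equation}
This is true for $\gamma=0$. Then $\Re P_w=O_*(\phi^{-2/3-\gamma})$ on the free surface. After reflection in the wall, the Poisson formula for a half-strip and Schauder estimates extend this bound to $\overline\Sigma$. Since $\Im P_w=0$ on the wall, the Cauchy--Riemann equations give $P_w=O_*(\phi^{-2/3-\gamma})$. Consequently
\[
\vartheta'=\Im\frac{V_w}V=-\frac{g\sin3\vartheta}{|V|^3}+O_*(\phi^{-4/3-\gamma}),
\]
and \eqref{boot} holds with $\gamma+1/3$ in place of $\gamma$. After four steps we reach $\gamma=4/3$. Then $P_w=O(\phi^{-2})$, which is \eqref{waveless}.
\end{proof}

\begin{proposition}\label{fixed}
Let $0<\ka\le\ka_0$. If $\cT\beta=\beta$, then $E\equiv0$.
\end{proposition}

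\begin{proof}
{\bf Step 1.} \emph{The residual on the wall.} Since $\beta=-2\arg Q$ is $C^1$, the function $\log R$ is locally H\"older continuous up to the wall. By \eqref{Dw} and \eqref{ric}, $h$ is then $C^{1,1/2}_{loc}$ and $Q$ is $C^{2,1/2}_{loc}$. Hence $\beta$ and $\log R$ are $C^{2,1/2}_{loc}$. It follows that
\[
\Phi=\frac Eq=q-\frac hq+2i\ka\frac{R_w}R
\]
is continuous on $\overline\Sigma$ and $C^1$ up to the wall. It is real on the free surface and purely imaginary on the axis.

By \eqref{Dw}, $q=\lambda Q$ on the wall for some function $\lambda>0$. Using \eqref{E} and \eqref{ric}, we find there
\[
\Phi=(\lambda-1)\Bigl(Q+\frac h{\lambda Q}\Bigr)+2i\ka\frac{\lambda'}\lambda.
\]
By \eqref{strict}, the factor multiplying $\lambda-1$ has positive real part. Therefore, at a wall point where $\Re\Phi=0$ and $\Im\Phi\ne0$, we have $\lambda=1$, $\lambda'\neq0$ and
\begin{equation}\label{sign}
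\Re\Phi_w\cdot\Im\Phi>0.
\end{equation}

{\bf Step 2.} \emph{A nodal line.} Assume $\Phi\not\equiv0$. By \eqref{E4}, $\Phi=ia_0u^n(1+O(u^2))$ near $u=0$, where $a_0\ne0$ is real and $n\ge3$. Hence there is a curve $\Gamma:t\mapsto w(t)$, which leaves the origin into $\Sigma$ in the direction $\arg u=\pi/n$, and on which $\Phi(w(t))=\pm it$ with a fixed sign. We continue it in $\Sigma$ to a maximal interval $0<t<t_*\le\infty$, choosing any branch at critical points of $\Phi$. The curve is simple.

Suppose that $w(t)$ has a finite accumulation point $w_*$ as $t\to t_*$. Then $t_*<\infty$ and $\Phi(w_*)=\pm it_*$, so $w_*\notin[0,\infty)$. Near $w_*$ the function $\Phi$ is holomorphic and nonconstant or, if $w_*$ is on the wall, has a nonzero derivative by \eqref{sign}. In both cases $w_*$ is an isolated preimage of $\pm it_*$, so $w(t)\to w_*$. There are three possibilities.

If $w_*\in\Sigma$, the curve can be continued, contrary to maximality. If $w_*$ is on the axis, then $\Gamma$ and $[w_*,0]$ enclose a domain on whose boundary $\Re\Phi=0$, which forces $\Phi\equiv0$. If $w_*$ is on the wall, then \eqref{sign} gives, for $t$ near $t_*$,
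\[
\Im\frac{dw}{dt}=\pm\frac{\Re\Phi_w}{|\Phi_w|^2}>0.
\]
So $\Gamma$ moves away from the wall, which is again a contradiction. We conclude that $\Re w(t)$ tends to $-\infty$ or to $+\infty$.

{\bf Step 3.} \emph{The two ends.} In the first case, let $\mathcal O$ be the domain between $\Gamma$ and the axis. In the second case, extend $\Phi$ by reflection across $(0,\infty)$, and let $\mathcal O$ be the domain between $\Gamma$ and its mirror image. In both cases $\Re\Phi=0$ on $\p\mathcal O$. Thus the function $v$ which equals $|\Re\Phi|$ in $\mathcal O$ and vanishes elsewhere is subharmonic in $\C$.

We need a growth bound for large $|\phi|$. We have $|h|\le C|\phi|$. Since $\arg R$ is bounded, $|R_w/R|\le C/d$. Near $+\infty$, Proposition \ref{est} gives $|q|^{\pm1}\le C\phi\,d^{-1/2}$. Near $u=1$, formula \eqref{A} gives $|A(-u)|^{\pm1}\le C/\operatorname{dist}(u,[1,\infty))$, so $|q|^{\pm1}\le Cd^{-1/2}e^{\pi|\phi|/2}$ near $-\infty$. Altogether,
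\[
|\Phi|\le Cd^{-1}\phi^2e^{\pi\phi_-/2}.
\]
Every nonnegative subharmonic function satisfies $v(w)^{1/2}\le C\int_{|z-w|<1}v^{1/2}$, see \cite{LS}. This removes the factor $d^{-1}$, and gives $v\le C\phi^2e^{\pi\phi_-/2}$ for large $|\phi|$.

In the first case $v$ is supported in a half-strip of width $1$ and is $o(e^{\pi|\phi|})$. In the second case it is supported in a half-strip of width $2$ and grows polynomially. The Phragm\'en--Lindel\"of principle gives $v\equiv0$. Hence $\Phi\equiv0$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{self} and the Schauder--Tychonoff theorem, $\cT$ has a fixed point in $\cK$. The theorem follows from Proposition \ref{fixed} and Lemma \ref{geom}.
\end{proof}

\subsection{Zero surface tension limit}

When $\ka=0$ we have $B=0$, and $E\equiv0$ means $q^2=h=-gD$.

\begin{proposition}\label{uniq}
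There is at most one principal bubble with $\ka=0$.
\end{proposition}

\begin{proof}
{\bf Step 1.} \emph{Normalization.} Given such a bubble, let $L=g^{1/3}$ and $z=\ell+i\xi=L(i-Z)$. Thus $\ell$ is the depth below the apex and $\xi$ is the distance to the wall. We replace $V$ by $V/L$ and $h$ by $h/L^2$. Then $V=dw/dz$, and $\Omega_+$ becomes $\{0<\xi<L,\ \ell<H(\xi)\}$, where $H$ decreases from $+\infty$ to $0$. By \eqref{Dw},
\begin{equation}\label{hz}
(h^2/2)_z=h+V^2,
\end{equation}
and $h=|V|^2=2\ell$ on the free surface. By \eqref{Dnu} and Proposition \ref{est}{\bf iv}, $\Im h<0$ in $\Omega_+$ and on the wall. On the rest of the boundary $\Im h=0$. We define
\[
m(\ell,\xi)=-\frac12\Im h^2+\int_0^\xi\Re V^2(\ell+i\xi')\,d\xi'.
\]
By \eqref{hz}, $m$ is harmonic, with $m_\ell=-\Im h$ and $m_\xi=-\Re h$. In particular,
\begin{equation}\label{wall}
m=-m_\ell m_\xi\qquad\text{on the wall}.
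\end{equation}
On the axis $m$ is constant, and letting $\ell\to-\infty$ shows that the constant is $1/L$. The function $\mu(\xi)=m(H(\xi),\xi)$ satisfies $\mu'=-2H$ and $\mu(L)=1/L$, so it is positive and decreasing.

We set $m=\mu(\xi)$ for $\ell>H(\xi)$. Then $m\in C^1(\R\times[0,L])$ and $m_\ell\ge0$. Moreover, $m=\mu(\xi)$ at every point where $m_\ell=0$. By Proposition \ref{est}{\bf ii},
\begin{equation}\label{up}
m=(L-\xi)\ell+o(|\ell|)\qquad\text{as }\ell\to-\infty.
\end{equation}

Consider the cross-section $0<\xi<\delta$ of the jet at a large depth $\ell$. By Proposition \ref{est}, on this section $V=\sqrt{2\ell}\,(1+O(1/\phi))$ and $h\sim2\ell$, and $\sqrt\ell/\phi\to0$. The flux $\int_0^\delta\Re V\,d\xi$ equals $1$. Hence $\delta\sqrt{2\ell}=1+O(1/\phi)$, and
\begin{equation}\label{jet}
H(\xi)\sim\frac1{2\xi^2},\qquad\mu(\xi)=\frac1\xi+o(1)\qquad\text{as }\xi\to0.
\end{equation}
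Integrating $m_\xi$ across the jet, we also obtain
\begin{equation}\label{down}
m(\ell,\xi)\sim m_\infty(\ell,\xi):=\max_{0\le t\le\sqrt{2\ell}}(2t-\xi t^2)\qquad\text{as }(\ell,\xi)\to(+\infty,0).
\end{equation}

{\bf Step 2.} \emph{Comparison of the profiles.} Take two principal bubbles, with $L_1\le L_2$. We claim that $H_1\le H_2$ on $(0,L_1]$. If not, \eqref{jet} shows that there is a least $\lambda>1$ such that $H_1(\xi)\le\lambda H_2(\xi/\lambda)$ on $(0,L_1]$, and that equality holds at some $\xi\in(0,L_1)$. Let $\psi_j$ be the stream functions, which equal $-1$ on the wall and $0$ on the rest of the boundary. By the maximum principle, $\psi_1(z)\ge\psi_2(z/\lambda)$ in the first fluid domain. Comparing normal derivatives at the contact point gives $\sqrt{2\ell}\le\lambda^{-3/2}\sqrt{2\ell}$ with $\ell>0$, which is false.

If $L_1=L_2$, it follows by symmetry that the two bubbles coincide.

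{\bf Step 3.} \emph{Sliding.} Suppose that $L_1<L_2$. By Step 2 and \eqref{jet}, $\mu_2\le\mu_1$. Fix $\lambda\in(L_1/L_2,1)$, and on $\R\times[0,L_1]$ put
\[
n_t(\ell,\xi)=\lambda^2m_2\Bigl(\frac{\ell+t}\lambda,\frac\xi\lambda\Bigr),\qquad v_t=n_t-m_1.
\]
The function $n_t$ satisfies \eqref{wall} and is nondecreasing in $t$. We have
\begin{equation}\label{mu}
\lambda^2\mu_2(\xi/\lambda)<\mu_1(\xi),\qquad\lambda^2m_\infty(\ell/\lambda,\xi/\lambda)\le\lambda^{3/2}m_\infty(\ell,\xi).
\end{equation}
By \eqref{down} and \eqref{mu}, $v_t<0$ for large $\ell$. By \eqref{up} and $\lambda L_2>L_1$, $v_t\to-\infty$ as $\ell\to-\infty$. Both statements are uniform for $t$ bounded above. On compact sets $v_t\to-\infty$ as $t\to-\infty$, whereas $v_t(0,0)\to+\infty$ as $t\to+\infty$. Hence, for some $t$, we have $v_t\le0$ everywhere and $v_t(z_0)=0$ at some point $z_0$.

At this point $\p_\ell n_t=\p_\ell m_1$. If the common value were zero, then $v_t(z_0)<0$ by \eqref{mu}. So it is positive, and $z_0$ lies either inside both fluid domains or on the wall. On the wall, \eqref{wall} gives $\p_\xi v_t(z_0)=0$. By the strong maximum principle or Hopf's lemma, $v_t$ vanishes near $z_0$. By analyticity it then vanishes on a half-line along which $\ell\to-\infty$. This contradicts $v_t\to-\infty$.
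\end{proof}

\begin{lemma}\label{bounds}
A principal bubble with $\ka=0$ satisfies $0.21<F<0.23$.
\end{lemma}

\begin{proof}
For $0<r<1$, let $\alpha(r)\in[0,1]$ be the value of $1-\beta/\pi$ at $s=1/r$. Then
\[
\log\frac{A(u)}{A(0)}=\int_0^1\frac{u\,\alpha(r)}{1+ru}\,dr.
\]
Put $a_j=\int_0^1r^j\alpha\,dr$ and $J=\int_0^1\alpha\,dr/(1+r)$. By \eqref{gB}, $\pi F^2=a_0e^{-3J}$. Since $q^2=h$, we have $\beta=\beta_h$, and \eqref{key} gives
\[
\alpha(r)\ge\frac12+\frac1\pi\arctan\Bigl(\frac1\pi\log(r^{-2}-1)\Bigr).
\]
The right-hand side is decreasing. At $r=0.1,0.2,\dots,0.9$ it exceeds
\[
0.80,\ 0.75,\ 0.70,\ 0.65,\ 0.60,\ 0.55,\ 0.50,\ 0.44,\ 0.36.
\]
Integrating the corresponding step function against $1$ and against $\frac1{1+r}-\frac12$ gives $a_0>1/2$ and $J-a_0/2>0.13$. Therefore
\[
F^2<\frac1\pi a_0e^{-3a_0/2}e^{-0.39}\le\frac2{3\pi e}e^{-0.39}<0.23^2.
\]

For the lower bound, we use the two identities
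\[
gA(u)A(-u)D=u^2,\qquad\pi(1-u^2)D_u=2\bigl(A(u)-A(-u)\bigr).
\]
Eliminating $D$ and comparing the coefficients of $u$ and $u^3$, we find $a_2=a_0(5a_1-1-a_0^2/6)$. Since $0\le\alpha\le1$, we have $a_2\le a_1$, $a_1\ge a_0^2/2$ and $J\le\log(1+a_0)$. The first two inequalities give $14a_0^2-3a_0-6\le0$, so $a_0<0.771$. The function $t/(1+t)^3$ decreases for $t\ge1/2$, and hence
\[
F^2\ge\frac{a_0}{\pi(1+a_0)^3}\ge\frac{0.771}{\pi(1.771)^3}>0.21^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\beta_\ka\in\cK$ correspond to principal bubbles. Any sequence $\ka\to0$ has a subsequence along which $\beta_\ka$ converges in $\cK$. Along it $g$ converges, and $A$, $Z$ and $E$ converge locally uniformly in the slit plane. The limit satisfies $E\equiv0$ with $\ka=0$, so it is a principal bubble by Lemma \ref{geom}. By Proposition \ref{uniq} it does not depend on the subsequence. The convergence of $Z$ near the imaginary axis gives the convergence of $\zeta_\ka$ in $C^\infty_{loc}$. The bounds on $F_*$ are those of Lemma \ref{bounds}.
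\end{proof}

\section{Rigidity of the principal bubbles}

In this section $\ka>0$, and constants may depend on a positive lower bound for $\ka$. For an arbitrary bubble, the functions $h=2B-2gy$ and $R=|V|/V$ are defined only on the free surface. There they satisfy
\begin{equation}\label{sys}
Vh_w=g(1+R^{-2}),\qquad2i\ka VR_w=h-V^2R^2.
\end{equation}
We use this system to continue them into $\Sigma$. Since $V\p_w=-\p_Z$ and $\ka>0$, the system is regular at the apex, where $(h,R)=(2B,-i)$. This is the point at which $\ka>0$ differs from $\ka=0$.

\begin{lemma}\label{far}
For a waveless bubble and large $M$, the solution $(h,R)$ extends to $\overline\Sigma\cap\{\phi\ge M\}$, and there
\[
R=1-igV^{-3}+O(\phi^{-5/3}),\qquad h-V^2R^2=O(\phi^{-1}).
\]
The number $M$ and the constants are uniform along a path as in Theorem \ref{thm3}.
\end{lemma}

\begin{proof}
By \eqref{waveless}, $V^3=3gw+O(1)$ and $V_w=gV^{-2}+O(\phi^{-7/3})$. Let $R_0=1-igV^{-3}$, and take as unknowns
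\[
p=h-V^2R_0^2,\qquad e=h-V^2R^2+6\ka g^2V^{-5}.
\]
From \eqref{sys},
\[
(h-V^2R^2)_w=\frac gV(1+R^{-2})-2VV_wR^2+\frac{iVR}\ka(h-V^2R^2).
\]
At $R=R_0$ the first two terms add up to $6ig^2V^{-4}+O(\phi^{-2})$. The last term in the definition of $e$ cancels the leading part. Similarly, $g(1+R_0^{-2})/V-(V^2R_0^2)_w=O(\phi^{-2})$. Expanding about $R=R_0$, we find that \eqref{sys} takes the form
\[
p_w=\frac{e-p}{3w}+N_1,\qquad e_w=\Bigl(\frac{iVR_0}\ka+\frac1w\Bigr)e-\frac pw+N_2.
\]
The functions $N_j(w,p,e)$ are holomorphic, and $N_j(w,0,0)=O(\phi^{-2})$. On any set $|p|,|e|\le C/\phi$, their Lipschitz constants in $(p,e)$ are $O(\phi^{-4/3})$. Moreover,
\[
\Im(VR_0)=(d-1)gU^{-2}+O(\phi^{-5/3})\le C\phi^{-5/3}.
\]

We integrate both equations from $+\infty$ along horizontal lines, using the integrating factor in the second one. In the norm $\sup_{\phi\ge M}\phi\max(|p|,|e|)$, the linear parts of the two integral operators have norms at most $2/3+o(1)$ and $1/2+o(1)$ as $M\to\infty$. For large $M$ we thus have a contraction on a ball of fixed large radius. Its fixed point is holomorphic in the half-strip and continuous up to the boundary.

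On the free surface, $\vartheta=\arg V$ satisfies $\vartheta=gU^{-3}+O(\phi^{-2})$ and $\vartheta'=O(\phi^{-2})$. Hence the given solution has $p,e=O(\phi^{-4/3})$. By the uniqueness of the fixed point on this line, it agrees with the solution just constructed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By elliptic regularity for the stream function, $A_\tau$ depends continuously on $\tau$, in $C^\infty$ on compact subsets of $\{\Re u\ge0\}$. Since $\cK$ is compact, the set of $\tau$ for which the bubble is principal is closed. We fix a point $\tau_0$ of this set and show that it is an interior point.

{\bf Step 1.} \emph{The bubble at $\tau_0$.} By Lemma \ref{far}, $q^2/h=1+O(\phi^{-5/3})$ on the wall for large $\phi$. By the uniqueness in Proposition \ref{slow}, $q=Q$ there. On each horizontal line of $\Sigma$, the equation $E=0$ is a Riccati equation for $q$ whose coefficients are continuous up to the wall. By continuous dependence, $q$ extends continuously to the whole wall, with value $Q$. Hence $\beta=\cT\beta$, so that \eqref{strict} holds, and \eqref{barrier} holds near $-\infty$.

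For $\phi\le-1$, choose the branch $\sqrt{gw}\sim-i\sqrt{g|\phi|}$. The function $\log(R/\sqrt{gw})$ has bounded imaginary part and is real on the axis. On the wall its modulus is at most $2\eps+o(1)$ as $\phi\to-\infty$. By reflection and the Poisson formula, the same bound holds across $\Sigma$.

{\bf Step 2.} \emph{Continuation for nearby $\tau$.} Fix a large $M$, and let $\tau$ be close to $\tau_0$. By continuous dependence, the solution of \eqref{sys} issuing from the apex exists on $\overline\Sigma\cap\{|\phi|\le M\}$, has $R\ne0$, and is uniformly close to the solution for $\tau_0$. Lemma \ref{far} continues it to $\phi\ge M$.

For $\phi\le-M$ we integrate leftwards along horizontal lines. Here $V=1+O(e^{\pi\phi})$. Write $R=\sqrt{gw}\,(1+r)$, and let $\delta$ be a small absolute constant. We may assume that $\eps<\delta/4$ was chosen in Section 4. By Step 1 and Proposition \ref{est}{\bf ii}, the inequalities $|r|<\delta$ and $|h/(gw)-1|<\delta^2$ hold at $\phi=-M$. As long as they hold,
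\[
h_w=g+O(1/|\phi|),\qquad\ka r_w=\sqrt{g|\phi|}\,\bigl(r+O(\delta^2)+o(1)\bigr),
\]
where the constant in $O(\delta^2)$ is absolute. Hence they persist for all $\phi\le-M$. We have continued $(h,R)$ to $\overline\Sigma$, with $R\ne0$ and $\arg R$ bounded.

{\bf Step 3.} \emph{The argument on the wall.} Put $\beta_\tau=-2\arg R$ on the wall. We claim that $0<\beta_\tau<b$. For $|\phi|\le M$ this follows from \eqref{strict} by continuity. For $\phi\ge M$, Lemma \ref{far} gives $\beta_\tau\sim2/(3\phi)$, while $b\sim4/(3\phi)$.

For $\phi\le-M$, note that $UR$ solves \eqref{ric}. At $\phi=-M$, the function $\sigma=\pi-\beta_\tau$ satisfies \eqref{barrier}, and $\Im h$ is close to $-g$. As long as \eqref{barrier} holds, $\Im h'=g\Im R^{-2}/U=O(\phi^{-2})$. So $\Im h$ stays close to $-g$, and \eqref{near} follows from Step 2. As in the proof of Proposition \ref{self}, \eqref{barrier} then propagates to $-\infty$. This proves the claim.

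{\bf Step 4.} \emph{Conclusion.} On the axis, \eqref{sys} is a real system for $(h,iR)$ with real data at the apex. Hence $R^2$ is real and negative there. The formula $A(-u)=-A(u)/R(u)^2$ and Schwarz reflection extend $A_\tau$ to a holomorphic function without zeros in $\C\setminus(-\infty,-1]$. Its argument is bounded, vanishes on $(-1,\infty)$, and equals $\pi-\beta_\tau$ on the upper side of the cut. Since $A_\tau(1)=1$, the Poisson formula gives \eqref{A}. The bubble at $\tau$ is therefore principal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} D. M. Ambrose and N. Masmoudi, \emph{The zero surface tension limit of two-dimensional water waves}, Comm. Pure Appl. Math. 58 (2005), 1287--1315.

\bibitem{BN} H. Berestycki and L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991), 1--37.

\bibitem{BC} G. Birkhoff and D. Carter, \emph{Rising plane bubbles}, J. Math. Mech. 6 (1957), 769--779.

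\bibitem{CS} B. Cou\"et and G. S. Strumolo, \emph{The effects of surface tension and tube inclination on a two-dimensional rising bubble}, J. Fluid Mech. 184 (1987), 1--14.

\bibitem{Cr} D. G. Crowdy, \emph{A new approach to free surface Euler flows with capillarity}, Stud. Appl. Math. 105 (2000), 35--58.

\bibitem{DT} R. M. Davies and G. I. Taylor, \emph{The mechanics of large bubbles rising through extended liquids and through liquids in tubes}, Proc. Roy. Soc. London A 200 (1950), 375--390.

\bibitem{DV} A. Doak and J.-M. Vanden-Broeck, \emph{Solution selection of axisymmetric Taylor bubbles}, J. Fluid Mech. 843 (2018), 518--535.

\bibitem{Du} D. T. Dumitrescu, \emph{Str\"omung an einer Luftblase im senkrechten Rohr}, Z. Angew. Math. Mech. 23 (1943), 139--149.

\bibitem{Ga} P. R. Garabedian, \emph{On steady-state bubbles generated by Taylor instability}, Proc. Roy. Soc. London A 241 (1957), 423--431.

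\bibitem{Gi} D. Gilbarg, \emph{Jets and cavities}, Handbuch der Physik, Vol. 9, Springer, 1960, 311--445.

\bibitem{KL} D. A. Kessler and H. Levine, \emph{Velocity selection for Taylor bubbles}, Phys. Rev. A 39 (1989), 5462--5465.

\bibitem{Le} H. Lewy, \emph{A note on harmonic functions and a hydrodynamical application}, Proc. Amer. Math. Soc. 3 (1952), 111--113.

\bibitem{LS} P. Li and R. Schoen, \emph{$L^p$ and mean value properties of subharmonic functions on Riemannian manifolds}, Acta Math. 153 (1984), 279--301.

\bibitem{MZ} M. Ming and Z. Zhang, \emph{Well-posedness of the water-wave problem with surface tension}, J. Math. Pures Appl. 92 (2009), 429--455.

\bibitem{PT} P. I. Plotnikov and J. F. Toland, \emph{The Fourier coefficients of Stokes' waves}, in Nonlinear Problems in Mathematical Physics and Related Topics I, Kluwer/Plenum, 2002, 303--315.

\bibitem{SSV} R. L. Schilling, R. Song and Z. Vondra\v cek, \emph{Bernstein Functions}, 2nd ed., De Gruyter, 2012.

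\bibitem{Ta} S. Tanveer, \emph{Some analytical properties of solutions to a two-dimensional steadily translating inviscid bubble}, Proc. Roy. Soc. London A 452 (1996), 1397--1410.

\bibitem{VB1} J.-M. Vanden-Broeck, \emph{Bubbles rising in a tube and jets falling from a nozzle}, Phys. Fluids 27 (1984), 1090--1093.

\bibitem{VB2} J.-M. Vanden-Broeck, \emph{Rising bubbles in a two-dimensional tube with surface tension}, Phys. Fluids 27 (1984), 2604--2607.

\bibitem{XT} X. Xie and S. Tanveer, \emph{Rigorous results in steady finger selection in viscous fingering}, Arch. Ration. Mech. Anal. 166 (2003), 219--286.

\end{thebibliography}

\end{document}
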